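\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Int}{int}
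\allowdisplaybreaks[4]

\title[Bernstein theorem for the scalar curvature equation]{The Bernstein Theorem for the Scalar Curvature Equation in Dimensions up to 8}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth entire graph over $\R^n$, $n\le 8$, with zero scalar curvature is a cylinder over a plane curve. No growth, convexity, ellipticity or sign condition is imposed. The proof rests on a Jacobi inequality for $\sigma_3$, which gives an $\varepsilon$-regularity theory near arbitrary cylinders, on a rigidity theorem for limits that contain a plane of codimension two, and on a Simons-type inequality that does not require tangent cones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns entire graphs $M=(x,u(x))\subset\R^{n+1}$ of constant scalar curvature. In terms of the principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$, the scalar curvature of $M$ is $2\sigma_2(\kappa)$. When a solution of $\sigma_2(\kappa)=1$ is magnified, the right-hand side tends to zero, and one arrives at
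\begin{equation}\label{eq:main}
\sigma_2(\kappa)=\sum_{i<j}\kappa_i\kappa_j=0 .
\end{equation}
This is the Euler--Lagrange equation of the total mean curvature \cite{Re}, just as $\sigma_1(\kappa)=0$ is that of the area. It is solved by every cylinder over a plane curve,
\begin{equation}\label{eq:cyl}
u(x)=h(a\cdot x)+\ell(x),\qquad a\in\R^n,\quad \ell\ \text{linear}.
\end{equation}
Since $h$ is arbitrary, \eqref{eq:main} has no interior curvature estimate. The corresponding rigidity question is the following.

\begin{problem}[Bernstein problem]\label{PROB}
Is every entire solution of \eqref{eq:main} of the form \eqref{eq:cyl}?
\end{problem}

For $n=2$ the answer is yes, by the cylinder theorem for complete flat surfaces \cite{HN}. For $n\ge3$, we know of no published answer without additional hypotheses. Our result settles Problem \ref{PROB} up to dimension eight.

\begin{theorem}\label{THM}
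Let $n\le8$, and let $u\in C^\infty(\R^n)$ solve \eqref{eq:main}. Then $u$ is of the form \eqref{eq:cyl}.
\end{theorem}

An entire graph cannot have $\sigma_2\equiv c>0$ \cite{Ch}, since its mean curvature would be at least $\sqrt{2c}$ in absolute value. Hence:

\begin{corollary}
For $n\le 8$, the smooth entire graphs over $\R^n$ with constant nonnegative scalar curvature are exactly the cylinders \eqref{eq:cyl}.
\end{corollary}

\begin{remark}
Barbosa and do Carmo \cite{BC} showed that scalar-flat cones in $\R^{m+1}$ with smooth link and $\sigma_3\neq0$ are unstable for $m\le7$, and that stable ones exist for $m\ge8$. As for minimal graphs \cite{Sim,BDG}, a graph gains one dimension over a cone, so $n=8$ is the expected threshold. We do not treat $n\ge9$ here.
\end{remark}

We briefly recall earlier work. For $\sigma_2(\kappa)=1$, interior curvature estimates are due to Heinz \cite{He} in dimension two and to Qiu \cite{Qiu} in dimension three. In dimension four, Fan and Shankar \cite{FS} obtained them, with a dependence on the modulus of continuity of $Du$, by the doubling method of Shankar and Yuan \cite{SY}. Qiu and Yan \cite{QY} then proved them in all dimensions, following the work of Li and Wu \cite{LW} on the Hessian equation. These estimates depend on a gradient bound and on the positivity of the right-hand side.

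For \eqref{eq:main}, the known results concern mostly $n=3$. Alencar, do Carmo and Elbert \cite{ACE} asked whether a complete stable scalar-flat hypersurface of $\R^4$ can have nowhere vanishing Gauss--Kronecker curvature. Partial answers appear in \cite{ASZ,SN,ACS}. In particular, there is no entire scalar-flat graph in $\R^4$ on which $|\sigma_3|/|H|^3$ \cite{SN} or $|\sigma_3|$ \cite{ACS} is bounded away from zero. In all dimensions, there is a gap theorem under smallness of $\int|H|^n$ \cite{Zh}.

Let us describe the proof. Two things separate \eqref{eq:main} from the minimal surface equation. No monotonicity formula is available, so blow-downs are not known to be cones. Moreover, the equation degenerates where the second fundamental form has rank one, so limits of solutions may have creases, thin sheets and thin tubes. The equation gives no a priori bound on $H$ beyond $L^1$.

We first build a regularity theory that tolerates large $H$. If the Gauss map is close to a great circle in measure, then it is close uniformly. This step adapts Bellettini's proof \cite{Bel} of the Schoen--Simon sheeting theorem. In that situation, a Jacobi inequality for $\sigma_3$ and the integral method of Schoen, Simon and Yau \cite{SSY} bound all principal curvatures except the largest one. The same estimate controls the set where the Jacobi inequality for $\log H$ fails, which is the obstruction met in \cite{SY,FS} for $n\ge5$. It follows that limits are almost convex away from a singular set of codimension three in the hypersurface.

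Next we prove that a limit containing a plane of codimension two is a cylinder. The argument is modeled on the boundary regularity theorem of Hardt and Simon \cite{HS}; compare \cite{DMYZ}. We then show that thin sheets, creases and concentration of $H$ each force such a plane. Two of these cases lead to a stable minimal hypersurface inside a hyperplane, once through a barrier construction as in \cite{HM}, and there the classical theorem of Simons is used. What remains is a limit with scale-invariant integral bounds on $H$. It is excluded by the stability inequality combined with two Pohozaev identities. Weighted divergence identities also replace tangent cones in the recent work \cite{HLW} on stable minimal hypersurfaces.

\bigskip\noindent{\bf Organization.} Section \ref{S2} collects notation and comparison principles. Section \ref{S3} contains the Jacobi inequalities, and Section \ref{S4} the resulting estimates under a small tilt assumption. In Section \ref{S5} we describe limits of solutions and their singular sets. Section \ref{S6} treats limits containing a plane. The integral curvature estimate is proved in Section \ref{S7}, and Theorem \ref{THM} in Section \ref{S8}.

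\section{Preliminaries}\label{S2}

\subsection{Reduction and notation}
By adding variables, we may take $n=8$. Equation \eqref{eq:main} says $|A|=|H|$, where $A$ is the second fundamental form and $H=\tr A$. So $D^2u=0$ wherever $H=0$. Let $U$ be a component of $\{H\ne0\}$. The field $1_UD^2u$ is locally Lipschitz with derivative $1_UD^3u$. It is therefore the Hessian of a function $\tilde u\in C^{2,1}_{\rm loc}$ with $\tilde u=u$ on $U$. One of $\pm\tilde u$ solves \eqref{eq:main} with $H\ge0$. If every such $\tilde u$ has the form \eqref{eq:cyl}, then the sets $U$ are disjoint, hence parallel, slabs or half-spaces, and $u$ has the form \eqref{eq:cyl}.

From now on $M\subset\R^9$ is the graph of such a function, and $\Omega$ is its closed epigraph. We call them \emph{admissible}. We write $e_*$ for the vertical direction, $\nu$ for the outer normal and $A=\nabla\nu$. Balls are balls of $\R^9$, and integrals are over $M$ with respect to area unless another measure is shown. Put
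\begin{gather*}
T=HI-A\ge0,\qquad N=TA,\qquad V=\tr(TA^2)=-3\sigma_3\ge0,\qquad b=\Big(\frac{2V}{3H}\Big)^{1/2},\\
Q=|\nabla A|^2-|\nabla H|^2=H^2|\nabla(A/H)|^2,\qquad y=\nabla\log H,\qquad \mu=H\,\cH^8\llcorner M .
\end{gather*}
Let $L=\Div(T\nabla\,\cdot\,)$ and $|\xi|_T^2=T(\xi,\xi)$. Quantities involving $1/H$ are taken on $\{H>0\}$, where $M$ is smooth. The vector fields containing them that we integrate by parts are locally Lipschitz and vanish on $\{H=0\}$. The Codazzi and Simons identities give $\Div T=\Div N=0$ and
\begin{equation}\label{eq:id}
LX=0,\quad L\nu=-V\nu,\quad LA_{ij}=\sum_{p,q}A_{pqi}A_{pqj}-H_iH_j-VA_{ij},\quad LH=Q-VH,
\end{equation}
where $X$ is the position vector. In particular, $L\psi=T:D^2\psi$ for functions $\psi$ on $\R^9$, and $T\,\cH^8\llcorner M$ is divergence free in $\R^9$.

We use a principal frame $e_i$ with $\kappa_1\ge\dots\ge\kappa_8$, and set $x_i=\kappa_i/H$, $t_i=1-x_i$, $T_i=Ht_i$. Greek indices run from $2$ to $8$. Since $\sum x_i=\sum x_i^2=1$, we have $-3/4\le x_i\le1$ and $t_\alpha\ge1/4$. If $H=1$, then
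\begin{equation}\label{eq:exp}
\sum x_\alpha=t_1=\tfrac12b^2+O(b^3),\qquad \sum x_\alpha^2=b^2+O(b^3).
\end{equation}
By \eqref{eq:exp} for small $b/H$, and by compactness otherwise,
\begin{equation}\label{eq:alg}
\begin{gathered}
b\approx\max_\alpha|\kappa_\alpha|\approx-\kappa_8,\qquad T\gtrsim \frac{b^2}{H}I,\qquad |T-H\pi_{e_1^\perp}|\lesssim b,\\
\text{and three of the numbers }T_i\kappa_i^2\text{ are }\gtrsim V .
\end{gathered}
\end{equation}
Here $\pi_E$ denotes the orthogonal projection onto $E$. Constants in $\lesssim$ are absolute, or depend on a fixed cutoff function or compact set.

\begin{lemma}\label{L:growth}
For Lipschitz $\varphi$ with compact support,
\begin{equation}\label{eq:stab}
\int V\varphi^2\le\int|\nabla\varphi|_T^2 .
\end{equation}
For every ball, $\cH^8(M\cap B_R)\lesssim R^8$, $\mu(B_R)\lesssim R^7$ and $\int_{B_R}V\lesssim R^5$. For $X\in M$, we have $|B_R(X)\setminus\Omega|\gtrsim R^9$.
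\end{lemma}
\begin{proof}
The function $-\ip{\nu,e_*}$ is a positive solution of $(L+V)w=0$, which gives \eqref{eq:stab}. Extend $\nu$ to $\R^9$ by vertical translation. Then $\Div\nu=H\ge0$, so $\Omega$ is outward minimizing for the perimeter. This gives the area and volume bounds. It also gives $\int_{B_R}H\,dX\lesssim R^8$. The field $H\nu-D_\nu\nu=2H\nu-\Div(\nu\otimes\nu)$ has divergence $2\sigma_2=0$ and normal component $H$. Hence, for a cutoff $\psi$,
\[
\int_MH\psi=\int_\Omega D\psi\cdot(H\nu-D_\nu\nu)\,dX\lesssim\int_{\R^9}(H|D\psi|+|D^2\psi|)\,dX+\int_M|D\psi|\lesssim R^7 .
\]
The bound for $V$ follows from \eqref{eq:stab}.
\end{proof}

\subsection{Comparison principles}
Following White \cite{Wh}, a relatively closed subset $Z$ of an open set is a \emph{$(7,0)$-set} if $\psi|_Z$ has no local maximum at a point where $D^2\psi$ has positive trace on every $7$-plane. It suffices to test with $D\psi\ne0$. Supports of stationary varifolds of dimension at least $7$ are examples. The class is closed under Hausdorff limits and closures of unions. In $\R^8$, the distance to a $(7,0)$-set is superharmonic off the set, and the strong maximum principle holds for touching by a hyperplane.

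A closed set is a \emph{supersolution} if it is never locally contained in, and tangent to, a smooth domain whose boundary has $\sigma_1>0$ and $\sigma_2>0$. Admissible epigraphs and their Hausdorff limits are supersolutions.

\begin{lemma}\label{L:sets}
Let $S$ be closed with locally finite $\cH^5$-measure.
\begin{enumerate}
\item[(i)] If a nonempty $(7,0)$-set of $\R^8$ lies in a half-space, then each of its blow-downs contains the hyperplane through $0$ parallel to the boundary of the half-space.
\item[(ii)] The closure of a $(7,0)$-set in the complement of $S$ is a $(7,0)$-set. No nonempty $(7,0)$-set lies in $S$.
\item[(iii)] If a supersolution lies locally on one side of a hyperplane $\Pi$, its intersection with $\Pi$ is a $(7,0)$-set.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A blow-down contains $0$, so the strong maximum principle applies.

(ii) A compact subset of $S$ has zero capacity for the kernel $|X|^{-5}$. It therefore carries a finite measure whose potential $\mathcal P$ is infinite at each of its points \cite[Chapter III]{La}. The traces of $D^2\mathcal P$ on $7$-planes are nonpositive. For the first assertion, replace $\psi$ by $\psi-\varepsilon\mathcal P$. For the second, take the compact set $Z\cap\partial B$, with $B$ centered on $Z$, and maximize $|X|^2-\mathcal P$ on $Z\cap\overline B$.

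(iii) Suppose $\psi$ violates the definition at a strict local maximum, with $D\psi\neq0$. For large $\Lambda$, the Hessian of $f=e^{\Lambda\psi}$ on $\Pi$ has $\sigma_1,\sigma_2>0$ near that point. For small $\varepsilon$, a translate of the graph of $\varepsilon f$ then touches the supersolution from outside, which is impossible.
\end{proof}

\begin{lemma}\label{L:hull}
Let $\Omega$ be admissible. A compact set $Z$ which is a $(7,0)$-set in $\R^9\setminus\Omega$ is contained in $\Omega$. Consequently, $\Omega\cap\Pi$ is outward minimizing in $\Pi$ for almost every hyperplane $\Pi$ of any parallel family.
\end{lemma}
\begin{proof}
Let $F=u-X_9$. Since $T\ge0$, we have $\tr_PD^2F\ge-C|\pi_PDF|$ on compact sets for every $7$-plane $P$. If $Z\not\subset\Omega$, then $F+\varepsilon e^{\Lambda|X|^2}$ attains its maximum over $Z$ in $\{F>0\}$ for small $\varepsilon$. Add to this function a large multiple of the square of its deviation from the maximum value. At the maximum point, the traces of the resulting Hessian are bounded below by
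\[
-C\varepsilon\Lambda e^{\Lambda|X|^2}\big|\pi_PD|X|^2\big|+\varepsilon e^{\Lambda|X|^2}\big(\Lambda^2\big|\pi_PD|X|^2\big|^2+14\Lambda\big)-o(1),
\]
where $o(1)\to0$ as the multiple tends to infinity. This is positive for large $\Lambda$, a contradiction. For the last assertion, minimize the perimeter in a ball of $\Pi$ among sets containing $\Omega\cap\Pi$. The closure of the minimizer is a $(7,0)$-set off $\Omega$.
\end{proof}

\subsection{Two known theorems}
The first is a tensorial form of Brendle's Sobolev inequality \cite{Br}, due to Wu and Yi \cite{WY}. If $S$ is a smooth positive definite symmetric tensor on a compact hypersurface $\Sigma^8$ with conormal $\eta$, then
\[
\Big(\int_\Sigma(\det S)^{1/7}\Big)^{7/8}\lesssim\int_\Sigma(|\Div S|+|S:A|)+\int_{\partial\Sigma}|S\eta|.
\]
Take $S=f(T+I)$ and use $\det(T+I)\gtrsim(1+H)^7$. By approximation, for $f\ge0$ with compact support,
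\begin{equation}\label{eq:sob}
\Big(\int(1+H)f^{8/7}\Big)^{7/8}\lesssim\int|T\nabla f|+|\nabla f|+Hf .
\end{equation}

The second is the theory of stable minimal hypersurfaces \cite{Sim,SS,Wi}. Let $m\le8$, and let $S\subset\R^m$ be closed with locally finite $\cH^{m-3}$-measure. Let $\Gamma$ be a properly embedded stable minimal hypersurface of $\R^m\setminus S$, with area at most $CR^{m-1}$ in all balls of radius $R$. Then $\overline\Gamma$ is smooth outside a discrete set, which is empty if $m\le7$. Sequences with uniform area bounds subconverge smoothly, possibly with multiplicity, outside such a set.

\begin{lemma}\label{L:simons}
Such a $\Gamma$ is a union of parallel hyperplanes, up to $S$, if $m\le7$. The same holds for $m=8$ if, for some $e\ne0$, the function $\ip{\nu_\Gamma,e}$ does not change sign on any component.
\end{lemma}
\begin{proof}
A tangent cone at infinity is smooth away from $0$, and is flat if $m\le7$. If $m=8$, then $f=\ip{\nu,e}$ has one sign on the link and solves $\Delta f+|A|^2f=0$ there. So the cone is flat, or it splits off a line and is again flat. Smooth convergence of the blow-down then gives $A\equiv0$.
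\end{proof}

\section{Jacobi inequalities}\label{S3}

The first inequality is a directional form of the computation in \cite{SY,FS}; see also \cite{QY}.

\begin{lemma}\label{L:kato}
We have $Q/H\ge\sum_i\varkappa(x_i)T_iy_i^2$, where
\[
\varkappa(x)=\frac{2(9+5x)}{9-4x+16x^2}.
\]
Moreover, $\varkappa\ge\frac12$ on $[-\frac34,1]$, $\varkappa\ge\frac43$ on $[-\frac9{32},1]$, $\varkappa\ge2$ on $[0,\frac9{16}]$, and $\varkappa\ge2+\frac52x$ on $[-\frac34,0]$.
\end{lemma}
\begin{proof}
For fixed $p$, put $a_j=A_{jjp}$. Then $\sum a_j=\sum x_ja_j=H_p$. Under these two constraints, the minimum of $a_p^2+3\sum_{j\ne p}a_j^2-H_p^2$ is $\varkappa(x_p)t_pH_p^2$. Now sum over $p$. The bounds on $\varkappa$ follow by clearing the denominator.
\end{proof}

Since $L\log H=Q/H-|y|_T^2-V$, this controls $\log H$ only where $b/H$ is small. The next inequality holds everywhere.

\begin{proposition}\label{P:JV}
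There are a function $\Theta\approx b^6$ and a locally Lipschitz vector field $\Xi$ such that, with $\mathcal G=Q/H+|\nabla\log\Theta|_T^2$,
\[
\Div\Xi\ge c\,\Theta\mathcal G-C\Theta V,\qquad |\ip{\Xi,\xi}|\lesssim\Theta\mathcal G^{1/2}|\xi|_T .
\]
\end{proposition}
\begin{proof}
We work where $V>0$, and normalize $H=1$ at the point considered. From $V=H^3-\tr A^3$ and \eqref{eq:id},
\[
\tfrac13LV+V^2=\sum_i(1-x_i^2)\Big(\sum_{p,q}A_{pqi}^2-H_i^2\Big)+2\sum_it_iH_i^2-2\sum_{i,k,p}t_px_iA_{ikp}^2 .
\]
For distinct $i,j,k$, the total coefficient of $A_{ijk}^2$ is
\[
2(x_i+x_j+x_k-1)^2+4(1-x_i^2-x_j^2-x_k^2)\ge0 .
\]
The remaining terms sum to $\sum_pt_pG_p$, where, with $a_j=A_{jjp}$ and $\tau=t_p$,
\[
G_p=\tau y_p^2+\sum_jd_ja_j^2,\qquad d_p=\tau,\qquad d_j=4t_j-\tau\quad(j\ne p).
\]
Let $v=\nabla\log V$, so that $y_p=\sum x_ja_j$ and $v_p=\frac3V\sum t_jx_ja_j$.

\begin{claim}\label{C1}
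$3G_p/V\ge\frac65v_py_p-\frac{27}{50}v_p^2$.
\end{claim}

The claim is proved at the end of this section. Put $\hat V=V/H^3$ and, for small $\varepsilon_0$ and $\gamma$,
\[
\Theta=H^6\min\{\hat V^{12/5},\varepsilon_0^{-3/5}\hat V^3\},\quad \Theta'=H^6\min\{1,\varepsilon_0^{-3}\hat V^3\},\quad \Xi=\Theta Tv+\gamma\Theta'Ty .
\]
Then
\begin{align*}
\Div(\Theta Tv)&\ge\Theta\sum_pT_p\big(3G_p/V-v_p^2+v_p(\log\Theta)_p\big)-3\Theta V,\\
\Div(\Theta'Ty)&=\Theta'\big(Q/H-|y|_T^2+T(y,\nabla\log\Theta')-V\big).
\end{align*}

\emph{Case 1: $\hat V>\varepsilon_0$.} Here $\nabla\log\Theta=\frac{12}5v-\frac65y$ and $\nabla\log\Theta'=6y$. By Claim \ref{C1}, the first bracket is at least $\frac{43}{50}v_p^2$. The second equals $Q/H+5|y|_T^2-V$.

\emph{Case 2: $\hat V<\varepsilon_0$.} Here $\nabla\log\Theta=\nabla\log\Theta'=3(v-y)$. Put $z=b^{-2}\sum x_\alpha a_\alpha$ and $\zeta^2=b^{-2}\sum a_\alpha^2$. We use \eqref{eq:exp} and $x_1a_1=y_p-b^2z$, and omit relative errors of size $O(b)$. Then $|z|\le\zeta$, $v_p=y_p+2z$, and
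\[
3G_p/V\ge2y_p^2+4y_pz+2\zeta^2\quad(p\ne1),\qquad 3G_1/V=2y_1^2+8\zeta^2 .
\]
Adding $2v_p^2-3v_py_p=-y_p^2+2y_pz+8z^2$, we find that the first bracket is at least $(y_p+3z)^2+\zeta^2$ for $p\ne1$, and at least $(y_1+z)^2+8\zeta^2$ for $p=1$. For small $\varepsilon_0$, it is therefore at least $c(v_p^2+y_p^2)$. For small $\gamma$, this absorbs the negative gradient terms of the second bracket.
\end{proof}

The last inequality is used where $H$ is much larger than $b$. Let $\cD=(A_{\alpha\beta l})_{\alpha,\beta\ge2,\ l\ge1}$, and put
\[
\cY=H^{-2}\big(\tfrac13\nabla V-N\nabla H\big),\qquad\mathcal E=\frac bH\Big(\frac QH+V\Big).
\]

\begin{proposition}\label{P:Jb}
We have $|\cY|\lesssim b\sqrt Q/H$, $|T\nabla(A/H)|\lesssim|\cD|+b\sqrt Q/H$, and
\begin{equation}\label{eq:Y}
\Div\cY=|\cD|^2/H-Hb^2+O(\mathcal E).
\end{equation}
Let $w=\ip{\nu,e}$ for a unit vector $e$, and let $w_0>0$. Where $w>w_0$,
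\begin{equation}\label{eq:Yw}
\Div\Big(\cY-\frac{b^2\nabla w}{H(w-w_0)}\Big)\ge\frac{w_0Hb^2-C\mathcal E}{w-w_0}.
\end{equation}
\end{proposition}
\begin{proof}
Since $\frac13\nabla V=N:\nabla A$ and $\Delta A=\nabla^2H+HA^2-H^2A$, we have
\[
\Div\cY=H^{-2}\nabla N\cdot\nabla A-|N|^2/H-2y\cdot\cY .
\]
If $b/H$ is bounded below, then $|\nabla A|^2\lesssim Q$, and the assertions on $\cY$ and $A/H$ are immediate. So let $H=1$ and let $b$ be small. By the formula for $Q$ and Lemma \ref{L:kato}, the quantities $\cD$, $A_{1\alpha l}$, $H_\alpha$ and $bH_1$ are $O(\sqrt Q)$. Put $s_l=\sum x_\alpha A_{\alpha\alpha l}=O(b\sqrt Q)$, so that $x_1A_{11l}=H_l-s_l$. This gives the bound on $T\nabla(A/H)$, and $\frac13V_l=t_1H_l+s_l+O(b^2\sqrt Q)$. Therefore
\[
\cY_1=s_1+O(b^2\sqrt Q),\qquad \cY_\alpha=O(b\sqrt Q),\qquad \nabla b^2=2s+O(b^2\sqrt Q).
\]
In particular, $|\nabla b|\le|\cD|+O(b\sqrt Q)$. Next,
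\[
\nabla N\cdot\nabla A=|\nabla H|^2+\sum_{i,k,l}(1-x_i-x_k)A_{ikl}^2=|\cD|^2+2H_1s_1+O(bQ),
\]
while $y\cdot\cY=H_1s_1+O(bQ)$ and $|N|^2=b^2+O(b^3)$. This proves \eqref{eq:Y}.

Finally, $\Div(\nabla w/H)=-Hw+T(e^\top,y)/H$. Completing the square in $\nabla w$,
\[
\Div\frac{b^2\nabla w}{H(w-w_0)}\le\frac{|\nabla b|^2}H-\frac{Hb^2w-C\mathcal E}{w-w_0}.
\]
Subtracting this from \eqref{eq:Y} gives \eqref{eq:Yw}.
\end{proof}

\noindent\emph{Proof of Claim \ref{C1}.} Let $\ell_j=x_j(1-\frac{3t_j}{5\tau})$, so that $\ell(a)=\sum\ell_ja_j=y_p-\frac{Vv_p}{5\tau}$. We have
\[
V\le t_1+\tfrac74(1-x_1^2)\le\tfrac92t_1\le\tfrac92\tau .
\]
Thus it suffices to prove $\sum d_ja_j^2+\tau\ell(a)^2\ge0$. We may assume $d_1<0$, so $p\ne1$. Put
\[
c=-x_p=\tau-1,\qquad m^2=\sum_{j\ne1,p}x_j^2\ge\tfrac16(t_1+c)^2 .
\]
The Cauchy--Schwarz inequality gives $2x_1+2m+c\le3$. Hence $x_1>x_0>m$ for $x_0=1-\tau/4$, and $d_j>0$ for $j\ne1$. By Cauchy--Schwarz again, it suffices to show $\sum\ell_j^2/d_j+1/\tau\le0$. Using $\sum x_j^2=1$, the left side equals $-\Delta/(100\tau^2)$, where
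\[
\Delta=\sum_jx_j^2\,\phi(t_j)-\frac{32}3\tau c^2,\qquad \phi(t)=\frac{289\tau t}{\tau-4t}-9t .
\]
We show that $\Delta\ge0$.

If $\tau\le\frac35$, then $x_1>\frac{17}{20}$ and $t_j\ge\tau$ for $j\ne1$. Hence
\[
\Delta\ge289\Big(t_1x_1^2-\frac\tau3(1-x_1^2)\Big)-9V-\frac{32}3\tau(1-x_1^2)\ge(93-41-13)t_1>0 .
\]

Let $\tau\ge\frac35$. The function $\phi$ is concave on $[1-m,1+m]$, and
\[
\phi(1+m)-\phi(1-m)=2m\Big(\frac{289\tau^2}{(4-\tau)^2-16m^2}-9\Big)\ge0 .
\]
So $\Delta\ge\Delta(c,m)$, the value of the same expression on the unit vector $(x_1,m,-c)\in\R^3$. Keep $c$ fixed and put $\alpha=x_1-x_0$, $\beta=x_0-m$, $\delta=(3c-1)^2/8$. Then $2x_0(\beta-\alpha)=\alpha^2+\beta^2+\delta$, and differentiation gives
\[
\frac{\partial\Delta(c,m)}{\partial(m^2)}=(x_1-m)\Big(\frac{289}{64}\,\tau^2\,\frac{(\beta-\alpha)^2+\delta}{\alpha^2\beta^2}-\frac{27}2\Big).
\]
Now $\beta-\alpha\ge\alpha\beta/x_0$, $\alpha\beta\le\tau x_0/4$ and $4x_0=2\tau-(3c-1)$. Therefore
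\[
\tau^2\frac{(\beta-\alpha)^2+\delta}{\alpha^2\beta^2}\ge\frac{\tau^2+2(3c-1)^2}{x_0^2}\ge\frac{32}9,\qquad
\frac{\partial\Delta(c,m)}{\partial(m^2)}\ge\frac{23}9(x_1-m)>0 .
\]
At $m=0$, write $c=2s/(1+s^2)$ with $|s|<1$. Then $1+2s-7s^2=(1+s^2)(\tau-4t_1)>0$, and
\[
\Delta(c,0)=8\tau c^2\,\frac{(1-5s)(3-14s)+s^2(1-9s+22s^2)}{1+2s-7s^2}.
\]
This is nonnegative unless $\frac15<s<\frac3{14}$. In that range $0.38<c<0.41$, the denominator exceeds $1$, and the numerator is at least $-\frac1{280}$. So $\Delta(c,0)\ge-c^2/20$. There we also have $m^2\ge c^2/6$, and $x_1-m\ge0.47$ as long as $m^2\le c^2/6$. Integrating the derivative over this interval adds at least $c^2/6$. Hence $\Delta\ge0$. \hfill\qed

\section{Estimates under a small tilt assumption}\label{S4}

Let $E\subset\R^9$ be a subspace of dimension $7$ or $8$, and let $g=|\pi_E\nu|$. By \eqref{eq:id} and \eqref{eq:alg},
\begin{equation}\label{eq:g}
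g(L+V)g=\sum_iT_i\kappa_i^2|\pi_{E\cap\nu^\perp}e_i|^2\ge c_0V,
\end{equation}
since $E\cap\nu^\perp$ has codimension at most two in the tangent space. We fix a small absolute constant $k_0>0$.

\begin{proposition}\label{P:sheet}
For $0<k\le k_0$, there is $\varepsilon>0$ with the following property. Let $\gamma=|\pi_E\nu|+\ip{a,\nu}$, where $\dim E=7$ and $|a|\le1$. Let $M'$ be a union of components of $M\cap B_2$. If $\int_{M'\cap\{\gamma>k/2\}}(1+H)\le\varepsilon$, then $\gamma\le k$ on $M'\cap B_1$.
\end{proposition}
\begin{proof}
For $h\le k$, the function $f=(\gamma-h)_+$ satisfies $(L+V)f\ge(c_0-h)V$ on $\{f>0\}$. Testing \eqref{eq:stab} with $f\psi$ gives $\int fV\psi^2\lesssim\int f^2H|\nabla\psi|^2$. Let $k_i=k(1-2^{-i-1})$, and let $m_i$ be the integral of $1+H$ over $M'\cap\{\gamma>k_i\}\cap B_{1+2^{-i}}$. Apply \eqref{eq:sob} to a cutoff times a truncation of $\gamma$ between $k_{i+1}$ and $k_{i+2}$. Since $|\nabla\gamma|\lesssim H$ and $|T\nabla\gamma|\lesssim\sqrt{HV}$, we obtain $m_{i+2}^{7/8}\le C(k)^{i+1}m_i$. Hence $m_i\to0$ if $m_0$ is small.
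\end{proof}

\begin{definition}
The \emph{regularity scale} $r(X)$, $X\in\R^9$, is the supremum of the radii $s$ such that $|\pi_E\nu|\le k_0$ on $M\cap B_s(X)$ for some $7$-dimensional subspace $E$.
\end{definition}

The function $r$ is positive, and it is $1$-Lipschitz or identically infinite. Where $g\le k_0$, \eqref{eq:g} gives $L(2k_0^2-g^2)\le-c_0V$. Thus for $\varphi$ supported in $B_{r(X)}(X)$,
\begin{equation}\label{eq:vstab}
\int V\varphi^2\lesssim k_0^2\int|\nabla\varphi|_T^2 .
\end{equation}

\begin{proposition}\label{P:L8}
If $r(0)\ge2$, then $\int_{B_1}(b^8H+b^6Q/H)\le C$. Moreover, $\int_{B_1}b^8H$ tends to zero with $\int_{B_2}V$.
\end{proposition}
\begin{proof}
Test Proposition \ref{P:JV} with $\psi^8$, and absorb the term $\Theta V$ by \eqref{eq:vstab} with $\varphi=\sqrt\Theta\,\psi^4$. This gives
\[
\int b^6(V+Q/H)\psi^8\lesssim\int b^6H\psi^6|\nabla\psi|^2 .
\]
As $V=\frac32Hb^2$, both assertions follow from H\"older's inequality and Lemma \ref{L:growth}.
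\end{proof}

To select the part of $M$ where $H\gtrsim\lambda$, we use, for $0<\varepsilon\le\frac14$,
\begin{equation}\label{eq:Phi}
\Phi=\big(1+(\lambda/H)^\varepsilon\big)^{-6/\varepsilon},\qquad q=\frac{d\log\Phi}{d\log H}=\frac6{1+(H/\lambda)^\varepsilon},\qquad W=q\Phi .
\end{equation}
Note that $\Phi\le\min\{1,(H/\lambda)^6\}$, $W\le\varepsilon$ and $-\varepsilon\le d\log q/d\log H\le0$. For small $b/H$, Lemma \ref{L:kato} gives $Q/H\ge\frac43|y|_T^2$. Elsewhere $\Phi\lesssim(b/\lambda)^6$. Hence
\begin{equation}\label{eq:JPhi}
\Phi\,L\log\Phi\ge\tfrac1{16}WQ/H-WV-C\lambda^{-6}b^6Q/H .
\end{equation}

\begin{lemma}\label{L:weight}
If $r(0)\ge4$, then for every $\delta>0$, uniformly in $\varepsilon$ and $\lambda$,
\begin{gather}
\int_{B_1}W(Q/H+V)\lesssim\int_{B_2}WH+\lambda^{-6},\label{eq:w1}\\
\int_{B_1}\Phi\frac bH(Q/H+V+H)\le\delta\int_{B_2}WH+C_\delta\lambda^{-6}.\label{eq:w2}
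\end{gather}
\end{lemma}
\begin{proof}
The right side of \eqref{eq:JPhi} is also a lower bound for $L\Phi$. Test with $\psi^2$, absorb $WV$ by \eqref{eq:vstab} with $\varphi=\sqrt W\psi$, and apply Proposition \ref{P:L8}. This proves \eqref{eq:w1}. For \eqref{eq:w2}, use \eqref{eq:w1} where $b/H\le\delta q$. Elsewhere $b\ge3\delta\min\{H,\lambda\}$, so $\Phi\le C_\delta(b/\lambda)^6$ and Proposition \ref{P:L8} applies.
\end{proof}

\section{Almost convexity and the singular set}\label{S5}

\begin{lemma}\label{L:convex}
Let $\cC$ be a component of $\Omega\cap B_{10}$ meeting $B_1$, and let $d=\dist(\cdot,\cC)$. Suppose $\eta=\int_{B_{20}}b^8H\le1$. Then, for an absolute $\alpha>0$:
\begin{enumerate}
\item[(i)] on $B_1$, the function $d$ is within $C\eta^\alpha$ of a convex function;
\item[(ii)] $d(X+\nu/2)=\frac12$ for all $X\in M\cap\cC\cap B_1$ outside a set over which $\int(1+H)\le C\eta^\alpha$.
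\end{enumerate}
\end{lemma}
\begin{proof}
By H\"older's inequality, $\mathfrak e=\int_{B_{20}}(1+H)(b+b^7)\lesssim\eta^{1/9}$. The map $\Psi(X,t)=X+t\nu$, $0<t<12$, has Jacobian $J=\prod(1+t\kappa_i)$. Fix a small $c$. Where $b\le c$, all factors of $J$ are at least $\frac12$, and $J\gtrsim1+tH$. Where $b>c$, the Jacobian and its cofactors are $O((1+H)b^7)$.

Call $(X,t)$ \emph{good} if $d(\Psi(X,t))=t$. For almost every $Y\in B_2$, the topology of $\Omega\cap B_t(Y)$ changes only at the preimages of $Y$ under $\Psi$. There a cell is attached, whose dimension is the number of negative factors in $J$. Since $\cC$ is a connected subset of $\Omega\cap B_{12}(Y)$, the $0$-cells on $\cC$ that are not good number at most as many as the $1$-cells. Cells of positive dimension have $b>c$. By the area formula,
\begin{equation}\label{eq:bad}
\int|J|\lesssim\mathfrak e\quad\text{over the pairs }(X,t)\in(M\cap\cC)\times(0,4)\text{ with }\Psi\in B_2\text{ that are not good.}
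\end{equation}
This proves (ii).

Let $0\le\varphi\in C_c^\infty(B_2\setminus\cC)$, let $a$ be a unit vector, and let $f(t)$ be a cutoff equal to $1$ on $[0,3]$ and vanishing near $4$. Piola's identity on $(M\cap\cC)\times(0,4)$ reads
\[
-\int(D_a\varphi)(\Psi)\,f\ip{\nu,a}J=\int\varphi(\Psi)\Big(f'\ip{\nu,a}^2+f\sum_i\frac{\kappa_i\ip{a,e_i}^2}{1+t\kappa_i}\Big)J .
\]
By \eqref{eq:bad}, the left side is $-\int D_a\varphi\,D_ad\,dY+O(\mathfrak e\|\varphi\|_{C^1})$. The right side is at least $-C\mathfrak e\|\varphi\|_{C^0}$. So the mollification $d_s$ of $d$ at scale $s$ satisfies $D^2d_s\ge-C\mathfrak es^{-10}$ where $d>s$. For $s=\mathfrak e^{1/11}$, the function $\max\{d_s,2s\}+Cs|Y|^2$ is convex, which proves (i).
\end{proof}

\begin{definition}
A \emph{limit} is a sequence of admissible epigraphs $\Omega_j$ which converges locally in the Hausdorff sense to a closed set $\Omega$, and whose regularity scales converge to a function $r$ with values in $[0,\infty]$. We denote it by $\Omega$, and pass to subsequences freely. Put $\Sing=\{r=0\}$ and $\Reg=\{r>0\}$. The limit is \emph{trivial} if $r\equiv\infty$. A \emph{cylinder} is a set $K\times E$, where $E$ is a $7$-dimensional subspace and $K\subset E^\perp$ is closed and convex.
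\end{definition}

By a diagonal argument, the class of limits is closed under translations, dilations and convergence. A blow-up at a point of $\Reg$ is trivial. A blow-down of a nontrivial limit has $0\in\Sing$.

\begin{lemma}\label{L:two}
Let $P_1,P_2$ be affine $7$-planes. Suppose that for each $R$ and large $j$, the set $\Omega_j$ contains uniformly Lipschitz graphs over $P_1\cap B_R$ and $P_2\cap B_R$, converging uniformly to these discs. Then for some $R$ and all large $j$, the two graphs lie in one component of $\Omega_j\cap B_{2R}$.
\end{lemma}
\begin{proof}
If the directions of $P_1$ and $P_2$ span $\R^9$, then the graphs intersect. Otherwise the planes are parallel, or their directions meet in dimension $6$. For large $R$, the two discs, suitably oriented, are then not area minimizing. In the first case compare with an annulus; in the second, blow down and round off the crossing. So, for large $j$, the minimizing current spanning the boundaries of the two graphs has mass less than the total area of the discs, by a fixed amount. Its support lies in $B_{2R}$, and in $\Omega_j$ by Lemma \ref{L:hull}. If the graphs were in different components, the current would split into two currents spanning the two boundaries separately. Their masses would add up to at least that total area, up to $o(1)$.
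\end{proof}

\begin{proposition}\label{P:trivial}
\begin{enumerate}
\item[(i)] There is $R_0$ such that, for admissible $\Omega$ with $r(X)\ge R_0s$, the set $\Omega\cap B_s(X)$ lies in one component of $\Omega\cap B_{R_0s}(X)$.
\item[(ii)] A nonempty trivial limit is a cylinder $K\times E$ with $K$ unbounded. If $X_j\in M_j$ is bounded, then every limit point of $\nu(X_j)$ lies in the polar of the recession cone of $\Omega$. In particular, $\Omega\ne\R^9$ in that case.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $r_j(0)\to\infty$, let $R_j\to\infty$ slowly, and let $\cC_j$ be a component of $\Omega_j\cap B_{R_j}$ meeting a fixed ball. By Proposition \ref{P:L8}, $\int_{B_{2R_j}}b^8H\lesssim1/r_j(0)$. By Lemma \ref{L:convex}, $\cC_j$ converges to a convex set $C$, and the measure $(1+H)\cH^8$ on $M_j\cap\cC_j$ concentrates on the normal bundle of $C$.

\emph{Step 1: $C$ is a cylinder.} Since $b\to0$ in $L^1_{\rm loc}$, the tensor $T$ converges to a stationary $7$-varifold supported in $C$, by \eqref{eq:alg}. If this varifold vanishes, then $M_j\cap\cC_j$ converges to a stationary $8$-varifold in $C$. If both vanish, then $C=\R^9$ by Proposition \ref{P:sheet}. A tangent cone at infinity of a nonzero such varifold lies in the recession cone of $C$. A stationary cone in a half-space lies in its boundary. So the tangent cone lies in the lineality space of $C$, which therefore has dimension at least $7$. The assertion on normals follows for $\cC_j$ from Proposition \ref{P:sheet}.

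\emph{Step 2: $K$ is unbounded.} Otherwise, after rescaling, $C=E$, and $e_*\in E$. Write $X=(x,t,z)$, where $t=X_9$ and $z\in E^\perp$. Consider
\[
S_j=\{(x,t,z)\in\Omega_j:\ |x|\le2,\ |z|\le1,\ t\le2,\ (x,2,z)\in\cC_j\}.
\]
This set is compact, because $M_j$ is an entire graph. It is relatively open in the part of $\Omega_j$ in this box, it lies in $\{|z|\le o(1)\}$, and it contains points near $0$. Let
\[
F_\tau=e^{t-\tau}+|x|^2-1-\Lambda|z|^2,
\]
with $\Lambda$ a large absolute constant. Then $F_\tau>0$ on $S_j$ for very negative $\tau$, while $F_1<0$ somewhere on $S_j$. Take the first $\tau<1$ at which $F_\tau$ vanishes on $S_j$. The zero lies in the interior of the box, and there $1\le e^{t-\tau}+|x|^2\le2$ and $\Lambda|z|=o(1)$. At that point, the boundary of $\{F_\tau\ge0\}$ has two principal curvatures comparable to $\Lambda$, and the others are bounded. This is impossible for a supersolution.

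\emph{Step 3: there is only one component.} Choose $z\in\partial K$ at which the tangent cone of $K$ is a half-plane or a line. By Proposition \ref{P:sheet} in small balls, $M_j\cap\cC_j$ consists of graphs of small slope near $z+E$. So it contains graphs over discs of $z+E$ as in Lemma \ref{L:two}. By that lemma, two components cannot both meet a fixed ball. This proves (i) by contradiction, and then (ii).
\end{proof}

\begin{lemma}\label{L:tangent}
Let $\Omega$ be a limit and let $X\in\Omega\cap\Reg$. Then $\Omega$ has a unique tangent cone $\cT_X$, which is a cylinder with unbounded section. The set $\Omega\cap B_s(X)$ lies within $Cs^{1+\alpha}$ of $X+\cT_X$, locally uniformly in $X$. If $M_j\ni X_j\to X$, then $X\in\partial\Omega$, and the limit points of $\nu(X_j)$ lie in the polar cone of $\cT_X$.
\end{lemma}
\begin{proof}
At scale $s$, the quantity $\eta$ of Lemma \ref{L:convex} is $O(s)$. With Proposition \ref{P:trivial}(i), it follows that $\dist(\cdot,\Omega)$ is within $Cs^{1+\alpha}$ of a convex function on $B_s(X)$. Hence $\dist(X+sv,\Omega)/s$ is monotone in $s$ up to an error $Cs^\alpha$. This gives the cone and the rate. Now apply Proposition \ref{P:trivial}(ii) to the blow-up.
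\end{proof}

In particular, if $v\in\Int\cT_X$, then near $X$ the sets $\Omega_j$ and $\Omega$ are uniformly Lipschitz epigraphs in the direction $v$. By a diagonal argument, the same holds for any sequence of limits converging to $\Omega$.

\begin{proposition}\label{P:sing}
There are $\delta,R_1>0$ such that $r(X)\le s$ implies $\int_{B_{R_1s}(X)}V\ge\delta s^5$. Consequently, for every limit and $s\le R$,
\begin{equation}\label{eq:count}
\{r\le s\}\cap B_R\ \text{is covered by}\ C(R/s)^5\ \text{balls of radius }s .
\end{equation}
A limit which is a cylinder as a set is trivial.
\end{proposition}
\begin{proof}
\emph{Step 1.} Suppose that a limit satisfies \eqref{eq:count} on compact sets, with some constant. Then $\Sing$ has locally finite $\cH^5$-measure. By Lemma \ref{L:growth}, its $s$-neighborhood has $(1+H)\cH^8$-measure $O(s^2)$ in the limit. If $\Omega$ agrees with a cylinder $K\times E$ near $X$, then by Lemma \ref{L:tangent} the normals become orthogonal to $E$ on $\Reg$ near $X$. So $X\in\Reg$ by Proposition \ref{P:sheet}. If $\Omega$ is a cylinder globally, the same argument gives $r\equiv\infty$. Likewise, $\Omega\cap\Reg$ is dense in $\Omega$.

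\emph{Step 2.} Put $\mathcal V(X,s)=s^{-5}\int V(1+|\cdot-X|/s)^{-10}$. By Lemma \ref{L:growth}, it suffices to bound $\mathcal V(X,s)$ from below when $r(X)\le s$. It is positive, since $V\equiv0$ forces $M$ to be a cylinder over a curve \cite{HN}. Suppose that there is no lower bound. On the $j$-th graph, replace $(X,s)$ by a pair $(X',s')$ with smaller $\mathcal V$, $r(X')\le s'\le s/2$ and $|X'-X|\le js$, as long as possible. The process stops, because $r$ is bounded below on compact sets. After rescaling,
\[
r_j(0)\le1,\qquad \mathcal V(0,1)\to0,\qquad \mathcal V(X,s)\ge\mathcal V(0,1)\ \text{ if }\ r_j(X)\le s\le\tfrac12,\ |X|\le j .
\]
Summing the last inequality over $s$-separated points gives \eqref{eq:count} on compact sets. We obtain a nontrivial limit to which Step 1 applies, and along which $V\to0$ in $L^1_{\rm loc}$.

\emph{Step 3.} By Proposition \ref{P:L8} and Lemma \ref{L:convex}, this limit is locally convex on $\Reg$, of local dimension $8$ or $9$. Let $C$ be a component of $\Omega\cap\Reg$. A generic triangle in its affine hull misses $\Sing$. If two sides of such a triangle lie in the relative interior of $C$, then so does the third, by local convexity and a sweep of the triangle by segments. Hence $\overline C$ is convex. The varifolds in Step 1 of Proposition \ref{P:trivial}, restricted to $C$, are stationary off $\Sing$. They are stationary everywhere by the $O(s^2)$ bound. So $\overline C$ is a cylinder.

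The closures of two components are disjoint. Indeed, their relative interiors are disjoint, so they are separated by a hyperplane. Through a common point, each would contain a $7$-plane lying in this hyperplane. These planes would meet in dimension at least $6$, which is too large for $\Sing$. The components are also locally finite, since a limit of $7$-planes in $\Omega$ contains a regular point. By Step 1, $\Sing=\emptyset$. By Lemmas \ref{L:tangent} and \ref{L:two}, there is only one component. So the limit is trivial, a contradiction.

Finally, \eqref{eq:count} follows from the lower bound and $\int_{B_R}V\lesssim R^5$.
\end{proof}

By Lemma \ref{L:tangent}, \eqref{eq:count} and the volume bound in Lemma \ref{L:growth}, compact subsets of $\Int\Omega$ lie in $\Omega_j$ for large $j$. Thus Lemma \ref{L:hull} passes to limits in the following form.
\begin{equation}\label{eq:hull}
\text{A compact set which is a $(7,0)$-set off a compact subset of $\Int\Omega$ lies in $\Int\Omega$.}
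\end{equation}

We call $X\in\partial\Omega\cap\Reg$ \emph{thick} if $\cT_X$ has interior points, and \emph{thin} otherwise. A thick point is a \emph{corner} if $\cT_X$ is not a half-space.

\begin{lemma}\label{L:thin}
Near a thin point, $\Omega$ lies in a hyperplane.
\end{lemma}
\begin{proof}
Suppose that, at a scale much smaller than $r$, the set $\Omega$ is close to a piece of a hyperplane. By Proposition \ref{P:trivial}, $\Omega_j$ is there the region between two graphs $v_-\le v_+$ of small slope. As $H\ge0$, the thickness $h=v_+-v_-$ is a supersolution of an equation in divergence form, with coefficients close to the identity. If the limit of $h$ vanishes at a point, it vanishes identically by the weak Harnack inequality. In that case, subtracting the two mean curvatures gives $H\to0$ in $L^1_{\rm loc}$. Since $|A|=H$, the limit sheet is flat. This settles the case in which $\cT_X$ is a hyperplane.

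Let $X=0$ and $\cT_0=\{X_1=0,\ X_2\ge0\}$, and let $e$ be the direction of $X_2$. The slab description holds in any cone strictly inside this half-hyperplane, near $0$, with slopes tending to zero. Let $m(s)$ be the minimum of $h$ on $B_{s/2}(se)$. Comparison with harmonic functions on a half-space gives $m(\theta s)\ge c\theta m(s)$ for each $\theta$ and all sufficiently small $s$, with $c$ independent of $\theta$. But $m(s)\lesssim s^{1+\alpha}$ by Lemma \ref{L:tangent}. Hence $m(s)=0$. So for small $s$, the set $\Omega$ agrees with a hyperplane $\Pi$ in some ball of radius $s/10$ inside $B_s$.

Now let $X'\in\Omega$ be near $0$, and suppose that $B_s(X')$ contains such a ball. At scale $s$ around $X'$, the set $\Omega$ is close to a cylinder with unbounded section. This cylinder must be $\Pi$ or a half-space of $\Pi$. By the first paragraph, $\Omega$ agrees with $\Pi$ away from the edge. So $B_{s/2}(X')$ contains such a ball of radius $s/20$. Iterating, we find $X'\in\Pi$.
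\end{proof}

\section{Limits containing a plane}\label{S6}

\begin{lemma}\label{L:frankel}
Let $C=K\times E$, where $K$ is a closed convex cone other than $\{0\}$ and $E^\perp$. Suppose that a limit $\Omega$ contains $C$, and that $C\setminus\Sing$ is open in $\Omega$. Then $\Omega=C$.
\end{lemma}
\begin{proof}
Let $\Omega'$ be the closure of $\Omega\setminus C$. By Proposition \ref{P:trivial}(i), for an absolute $\theta>0$,
\begin{equation}\label{eq:sep}
\dist(X,\Omega')\ge\theta r(X)\qquad\text{for }X\in C .
\end{equation}
This passes to limits of translates and dilates.

\emph{Step 1: $C$ is $\{X_1\le0\}$ or $\{X_1=0\}$.} Let $\mu$, $T$ and $\mathbf V$ also denote the limit measures of $H$, $T$ and $V$. Put $S_h=\{|X_1|\le h\}$. Along $C\setminus\Sing$, the $M_j$ are one or two graphs with $H\ge0$ converging to a hyperplane, so $\mu$ is carried by $\Omega'$. On $\Omega'\cap S_h$ we have $r\lesssim h$ by \eqref{eq:sep}. By Proposition \ref{P:sing} and Lemma \ref{L:growth},
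\[
\mu(S_h\cap B_R)\lesssim h^2\,\mathbf V(S_{Ch}\cap B_{2R})\qquad\text{for }R\ge Ch .
\]
Test $\Div T=0$ with $\operatorname{sgn}(X_1)(4h-|X_1|)_+\psi^2DX_1$. The jump at $X_1=0$ contributes nothing, since $\mu(S_{h'}\cap B_R)=O(h'^2)$. We obtain
\[
\int_{S_{2h}}\psi^2\,dT(DX_1,DX_1)\lesssim h^2\int_{S_{4h}}|D\psi|^2\,d\mu .
\]
Now apply \eqref{eq:stab} to $\psi$ times a cutoff in $X_1/h$. This gives
\[
\mathbf V(S_h\cap B_R)\lesssim R^{-2}\mu(S_{4h}\cap B_{2R})\lesssim(h/R)^2\,\mathbf V(S_{Ch}\cap B_{4R}).
\]
Iterate three times, use $\mathbf V(B_R)\lesssim R^5$, and let $R\to\infty$. Then $\mathbf V=0$. So $\Omega$ is trivial by Proposition \ref{P:sing}, and $\Omega=C$ by \eqref{eq:sep}.

\emph{Step 2: $K$ is a ray or a sector of angle less than $\pi$.} By Step 1 and compactness, $r(X)\ge c\dist(X,E)$ on $\partial C$. Let $\vartheta$ be the angle around $E$, defined on the complement of $C$. By \eqref{eq:sep}, $\vartheta$ stays in a compact subinterval on $\Omega'\setminus E$, and $\Omega'$ is a supersolution off $E$.

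Suppose that $\Omega'\setminus E\ne\emptyset$. After translating along $E$, dilating and passing to a limit, we may assume that $\vartheta$ attains its infimum $\vartheta_0$ on $\Omega'\setminus E$. Let $Z=\Omega'\cap\{\vartheta=\vartheta_0\}$. By Lemma \ref{L:sets}(iii), $Z$ is a $(7,0)$-set in an open half-hyperplane bounded by $E$. Since $\Omega'\cap E\subset\Sing$, its closure is a $(7,0)$-set by Lemma \ref{L:sets}(ii). By Lemma \ref{L:sets}(i), a blow-down of $\Omega'$ contains $E$. This contradicts \eqref{eq:sep} and \eqref{eq:count}.
\end{proof}

\begin{proposition}\label{P:thin}
A limit with a thin point is trivial.
\end{proposition}
\begin{proof}
Let $C$ be the component of $\Omega\cap\Reg$ containing the thin point. By Lemma \ref{L:thin}, $C$ lies in a hyperplane $\Pi$, with unit normal $n$, and $e_*$ is parallel to $\Pi$. Let $\Gamma$ be the relative boundary of $C$ in $\Pi\cap\Reg$. At each point of $\Gamma$, the tangent cone is a half-space of $\Pi$. By the uniform rate in Lemma \ref{L:tangent}, its outer normal $n_\Gamma$ is continuous. So $\Gamma$ is a $C^1$ hypersurface of $\Pi$, and $\ip{n_\Gamma,e_*}\le0$.

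\emph{Step 1: $\Gamma$ is minimal.} Near $C$, the area measures converge to $2\cH^8\llcorner C$, and the limit of $\mu_j$ is carried by $\Gamma$. Taking first variations,
\begin{equation}\label{eq:fv}
\nu\,\mu_j\to2n_\Gamma\,\cH^7\llcorner\Gamma .
\end{equation}
By Proposition \ref{P:L8}, $b\to0$ in $L^3_{\rm loc}$ near $C$. So $T$ converges to a stationary $7$-varifold with support $\Gamma$. Hence $\Gamma$ is a viscosity solution of the minimal surface equation, and is smooth. It has Euclidean area growth by \eqref{eq:fv}.

\emph{Step 2: $\Gamma$ is stable.} In $\mu_j$-measure, $e_1^\perp$ converges to the tangent plane of $\Gamma$. In particular, $\pi_{e_1^\perp}n^\top\to0$. By Proposition \ref{P:L8}, $b^2$ is uniformly integrable with respect to $\mu_j$, so $Nn^\top\to0$ in $L^1_{\rm loc}$. Let $g=|\pi_\Pi\nu|$. Then $\Div(g^2T)=-2\ip{\nu,n}Nn^\top\to0$. By the constancy theorem, $g^2\mu_j\to\theta\,\cH^7\llcorner\Gamma$ with $\theta$ locally constant, and $\theta>0$ by \eqref{eq:fv}. Also $\pi_\Pi\nu-gn_\Gamma\to0$, by Lemma \ref{L:tangent}.

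Let $\xi$ be a smooth, compactly supported $2$-tensor on $\R^9$ with values in $\Pi\otimes\Pi$, tangent to $\Gamma$ along $\Gamma$. Integrating the divergence of $gT\xi\nu$, we find
\[
\int g\,\xi:N\ \longrightarrow\ \int_\Gamma\theta\,\xi:A_\Gamma .
\]
By \eqref{eq:g}, $g(L+V)g\ge|N|^2/H$ on $\{g\ge\delta\}$ for each $\delta>0$, up to an error tending to zero in $L^1_{\rm loc}$. Test \eqref{eq:stab} with $g\psi$, and use the Cauchy--Schwarz inequality:
\[
\int_\Gamma\theta|A_\Gamma|^2\psi^2\le\liminf\int\psi^2g(L+V)g\le\lim\int g^2|\nabla\psi|_T^2=\int_\Gamma\theta|\nabla_\Gamma\psi|^2 .
\]

\emph{Step 3.} By Lemma \ref{L:simons}, $\overline C$ is $\Pi$, a half-space of $\Pi$, or a strip in $\Pi$. In the last case, \eqref{eq:count} provides points of the strip at which $r$ is arbitrarily large. By Proposition \ref{P:trivial}(i), a suitable blow-down around these points is a trivial limit equal to a $7$-plane. This contradicts Proposition \ref{P:trivial}(ii). In the other cases, $\Omega=\overline C$ by Lemma \ref{L:frankel}.
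\end{proof}

\begin{proposition}\label{P:plane}
A limit containing a $7$-plane is trivial.
\end{proposition}
\begin{proof}
Suppose that $\Omega$ is nontrivial and contains a $7$-dimensional subspace $E$. Let $\Omega^\infty=\lim\Omega^i$ be a blow-down, where $\Omega^i=s_i\Omega$. Neither $\Omega$ nor $\Omega^\infty$ has thin points.

\emph{Step 1: the tangent cone of either set is constant along $E\cap\Reg$.} Fix $v\in E^\perp$. The set $G=\{X\in E\cap\Reg:v\in\Int\cT_X\}$ is open. Let $X_0\in\overline G\cap\Reg$, and let $v_0\in\Int\cT_{X_0}$. Take a small ball $B\subset E$ about $X_0$ whose boundary meets $G$. For $v'\in E^\perp$ near $v$, consider the minimal graph over $B$ in $E+\R v'$ whose boundary values are a small nonnegative bump supported in $G$. After translation by $\varepsilon v_0$, its boundary lies in $\Int\Omega$. By \eqref{eq:hull} and $\varepsilon\to0$, the graph lies in $\Omega$. It is positive at $X_0$. Shrinking the bump, we get $v'\in\cT_{X_0}$. So $G$ is open and closed in the connected set $E\cap\Reg$.

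\emph{Step 2: the tangent cone $C=K\times E$ of $\Omega^\infty$ along $E$ is contained in $\Omega$.} Let $v\in\Int K$, and let $X_0\in E$ be a regular point of $\Omega^\infty$. The $\Omega^i$ contain $E$ and are uniformly Lipschitz epigraphs near $X_0$. So for some $s_0>0$ and all large $i$,
\begin{equation}\label{eq:collar}
X+sv\in\Int\Omega^i\qquad\text{for }X\in E\cap B_{s_0}(X_0),\ 0<s<s_0 .
\end{equation}
By Step 1, $v$ is interior to the tangent cone of $\Omega$ along all of $E\cap\Reg$. Let $Z=(E+\R_+v)\setminus\Int\Omega$, with $\R_+=(0,\infty)$. Then $\overline Z\cap E\subset\Sing$.

The set $Z$ is a $(7,0)$-set in the open half-hyperplane. Indeed, if $\psi$ violated the definition at a strict local maximum $Y$, then \eqref{eq:hull} applied to $\{\psi\ge\psi(Y)\}\cap\overline{B_\delta(Y)}$ would give $Y\in\Int\Omega$. If $Z\ne\emptyset$, then by Lemma \ref{L:sets} the limit of $s_iZ$ contains $E$. This contradicts \eqref{eq:collar}. Hence $C\subset\Omega$, and so $C\subset\Omega^\infty$. Note that $C\ne\R^9$.

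\emph{Step 3.} Suppose that a point $Y$ of an open face of $C$ lies in $\Int\Omega^\infty$. Take a ball in that face, tangent to $E$ at a regular point $X_0$, with $Y$ on its boundary. Consider the minimal graph over this ball, directed out of $C$, whose boundary values are a small bump near $Y$. As in Step 1, it lies in $\Omega^\infty$. By the Hopf lemma, it leaves $C$ at a positive angle at $X_0$. This contradicts $\cT_{X_0}=C$. Thus $\partial C\subset\partial\Omega^\infty$.

Near regular points of $\partial C$, both sets are Lipschitz epigraphs in a common direction, so they agree. By Lemma \ref{L:frankel}, $\Omega^\infty=C$. Then $\Omega^\infty$ is trivial, although $0\in\Sing$.
\end{proof}

\section{Integral curvature estimates}\label{S7}

We use the weights \eqref{eq:Phi} along a sequence $M_j$, with parameters $\varepsilon_j$ and $\lambda_j\to\infty$. Suppose that, for some numbers $m_j$,
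\begin{equation}\label{eq:norm}
\lambda_j^{-6}=o(m_j),\qquad\int_{B_R}\Phi H\le C_Rm_j\quad\text{for all }R .
\end{equation}
Let $\psi$ be a cutoff with compact support in $\Reg$, on which $w-w_0$ is bounded below by a positive constant. Test \eqref{eq:Yw} and \eqref{eq:Y} with $\Phi\psi^2$. The terms containing $\mathcal E$ or $\nabla\psi$ are $o(m_j)$ by \eqref{eq:w2}. For the terms containing $\nabla\Phi=Wy$, use $b|y|\lesssim\sqrt Q$ and $|\nabla w|\le H\sqrt{1-w^2}$. We obtain
\begin{align}
\int\psi^2\Phi V\frac{w_0}{w-w_0}&\lesssim\int\psi^2W\Big(\frac QH+V\Big)\Big(1+\frac{\sqrt{1-w^2}}{w-w_0}\Big)+o(m_j),\label{eq:A}\\
\int\psi^2\Phi\frac{|\cD|^2}H&\lesssim\int\psi^2\Big(\Phi V+W\frac QH\Big)+o(m_j).\label{eq:B}
\end{align}
Let $\omega$ be the limit of $m_j^{-1}\Phi\mu_j$, regarded as a measure on pairs $(X,E)$ with $E=e_1^\perp$. By \eqref{eq:w2}, $T/H$ may be replaced by $\pi_E$ in this limit on $\Reg$.

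\begin{proposition}\label{P:corner}
A limit with a corner is trivial.
\end{proposition}
\begin{proof}
Let $0$ be a corner. By Proposition \ref{P:thin}, we may assume that there are no thin points.

\emph{Step 1: a definite part of $\mu_j$ sits at arbitrarily large $H$.} For small $s$ and large $j$, we have $\mu_j(B_s)\ge c_1s^7$, since otherwise $\partial\cT_0$ would support a stationary varifold. Take $\varepsilon=\frac14$ and $\lambda=\delta/s$, with $\delta$ small. By the area bound, $\int_{B_s}\Phi H\ge c_2s^7$, with $c_2$ independent of $s$.

For $s<\rho\ll r(0)$, define $G(\varrho)$, $\varrho=|X|$, by $G=0$ for $\varrho\ge\rho$ and $G'=-\varrho(\max\{\varrho,s\}^{-7}-\rho^{-7})$ for $\varrho<\rho$. Then $0\le G\lesssim\max\{\varrho,s\}^{-5}$, and on $B_\rho$,
\[
LG\le7\rho^{-7}H-7s^{-7}H1_{B_s}+Cb\varrho^{-7}.
\]
By Proposition \ref{P:L8}, $\int_{B_\varrho}b\lesssim\varrho^{7+1/9}$ and $\int_{B_\varrho}V\lesssim\varrho^{5+1/4}$. Testing \eqref{eq:JPhi} with $G$ gives
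\[
c_2\le s^{-7}\int_{B_s}\Phi H\le\rho^{-7}\int_{B_\rho}\Phi H+C\rho^{1/9}+C\lambda^{-6}s^{-5}.
\]
Fix $\rho$ small, and let $s\to0$. We find $c_3>0$ such that $\liminf\mu_j(B_\rho\cap\{H\ge\Lambda\})\ge c_3$ for every $\Lambda$.

\emph{Step 2.} Take $m_j=1$, and let $\varepsilon_j\to0$ and $\lambda_j\to\infty$ so slowly that $\omega$ has positive mass in $\overline{B_\rho}$. As $W\le\varepsilon_j$, \eqref{eq:w1} gives $\int W(Q/H+V)\to0$ on compact subsets of $\Reg$. Near a thick point, $w\ge2w_0>0$ for a suitable $e$. So \eqref{eq:A} and \eqref{eq:B} give $\int\Phi|\cD|^2/H\to0$ on such sets.

Let $a\in\R^9$, and integrate the divergence of $\Phi f(X,A/H)\,Ta^\top$, for smooth $f$ compactly supported over $\Reg$. By the bound for $T\nabla(A/H)$ in Proposition \ref{P:Jb}, only the derivative of $f$ in $X$ survives:
\[
\int\ip{D_Xf(X,E),\pi_Ea}\,d\omega=0 .
\]
Thus $\omega$ is invariant, within $\Reg$, under translation of $X$ along $E$. A $7$-plane minus $\Sing$ is connected. So $\Omega$ contains a $7$-plane, and Proposition \ref{P:plane} applies.
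\end{proof}

We call a limit \emph{split} if it is invariant under translations in some direction $e$.

\begin{lemma}\label{L:sandwich}
Let $\Omega$ be a limit, and let $\Pi$ be a hyperplane with unit normal $\nu_0$, parallel to a unit vector $e$. Then $\Omega$ is trivial in each of the following cases.
\begin{enumerate}
\item[(i)] $\Omega$ is invariant along $e$, and $\Pi\cap\partial\Omega$ contains a nonempty $(7,0)$-set $Z$ at whose regular points $\nu_0$ is an outer normal of $\Omega$.
\item[(ii)] $\Omega+\R_+e\subset\Omega$, and $\Omega$ lies on the side of $\Pi$ opposite to $\nu_0$ and meets $\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\Omega$ is nontrivial. Then it has no thin points and no corners, and $\Pi\not\subset\Omega$. In case (ii), put $Z=\Omega\cap\Pi$, which is a $(7,0)$-set by Lemma \ref{L:sets}(iii). In case (i), we may take $Z$ invariant along $e$. The set $\Sing$ is invariant too, by the last assertion of Proposition \ref{P:sing} applied to blow-ups. In that case we carry out the construction below in the cross-section of $\Pi$, which is $\R^7$.

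Let $G_\varepsilon=\{X\in\Pi:X-\varepsilon\nu_0\notin\Omega\}$. By Lemma \ref{L:hull} and passage to the limit, $G_\varepsilon$ is inward minimizing for almost every $\varepsilon$. For small $\varepsilon$, it contains a fixed ball. It also stays at positive distance from any given compact subset of $Z\setminus\Sing$, since $-\nu_0\in\Int\cT_X$ there.

Let $d=\dist(\cdot,Z)$. Fix a large ball $B$ and a small neighborhood $U$ of $\Sing$. For small $\varepsilon$, and then small $\delta$, minimize the perimeter in $B$ among sets $F$ with
\[
G_\varepsilon\subset F\subset\{d>\delta\}\cup U\ \text{ in }B,\qquad F=G_\varepsilon\ \text{ outside }B .
\]
Consider a competitor that differs from $F$ only within $(B\setminus\overline U)\cap\{d>\delta/2\}$. Taking its union with $G_\varepsilon$ does not increase its perimeter. Neither does removing its part in $\{d\le\delta\}\setminus U$, since $d$ is superharmonic. So $\partial F$ is a locally minimizing, stable minimal hypersurface in $B\setminus\overline U$, disjoint from $Z$. Comparison with $(F\setminus B_s)\cup G_\varepsilon$ gives Euclidean area bounds.

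Let $B$ exhaust $\Pi$, let $U$ shrink, and let $\varepsilon\to0$. Then $\partial F$ converges to a stable minimal hypersurface $\Gamma$ off $\Sing$. It is nonempty, because $\partial F$ separates the fixed ball from a regular point of $Z$. In case (ii), $\Gamma=\partial Z$ off $\Sing$. Since $Z+\R_+e\subset Z$, the normal component of $e$ has one sign on each component of $\Gamma$. By Lemma \ref{L:simons}, in both cases $\overline\Gamma$ contains a hyperplane $P$ of $\Pi$.

Over compact subsets of $P\setminus\Sing$, one sheet of $\partial F$ is a graph converging to $P$, and it is disjoint from $Z$. The parts of $Z$ on its two sides converge to $(7,0)$-sets off $\Sing$. These lie in the two closed half-spaces bounded by $P$, and they cover $Z\setminus\Sing$. By Lemma \ref{L:sets}, a blow-down of $Z$ contains a $7$-plane. Proposition \ref{P:plane}, applied to the blow-down of $\Omega$, gives a contradiction.
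\end{proof}

\begin{proposition}\label{P:tail}
For every $a<2$ there is $C_a$ such that every split limit with $r(0)\le1$ satisfies
\[
\limsup_j\mu_j(B_1\cap\{H\ge\lambda\})\le C_a\lambda^{-a}\qquad\text{for all }\lambda\geq1.
\]
\end{proposition}
\begin{proof}
We may assume $a>0$. Let $\mathfrak m(\lambda)$ be the supremum of the left side over all such limits. It is bounded and nonincreasing on $(0,\infty)$. If the assertion fails, there are $\lambda_i\to\infty$ such that $m_i=\mathfrak m(\lambda_i)$ satisfies
\[
\lambda_i^am_i\to\infty,\qquad\mathfrak m(s\lambda_i)\le2\max\{1,s^{-a}\}m_i\quad\text{for all }s>0 .
\]
Take $\varepsilon=\frac14$ and $\lambda=\lambda_i$ in \eqref{eq:Phi}. Rescaling and summing over dyadic levels of $H$, we get for every split limit
\[
\limsup_j\int_{B_s(X)}\Phi H\lesssim s^7\max\{1,s^{-a}\}m_i\qquad\text{whenever }r(X)\le s .
\]
A diagonal sequence of near-extremal limits therefore gives a nontrivial split limit $\Omega$ satisfying \eqref{eq:norm}, with $\omega\ne0$. By \eqref{eq:count} and $a<2$, the measure $\omega$ gives no mass to $\Sing$.

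\emph{Step 1: $\int\Phi V=o(m_i)$ on compact subsets of $\Reg$.} The limit has no thin points and no corners. By Lemma \ref{L:tangent}, given $\delta>0$, each regular boundary point has a neighborhood on which $w\ge1-\delta$, for a suitable $e$ and large $i$. Apply \eqref{eq:A} with $w_0=1-2\delta$, and sum over a partition of unity. By \eqref{eq:w1}, $\int\Phi V\lesssim\sqrt\delta\,m_i+o(m_i)$, with a constant independent of $\delta$.

\emph{Step 2.} Let $\eta$ be smooth, with $\{\eta\ge0\}$ compact in $\Reg$, and let $p$ be a large constant. Where $\eta>0$,
\[
\frac{L(\Phi\eta^p)}{\Phi\eta^p}=L\log\Phi+p\frac{L\eta}\eta-p|\nabla\log\eta|_T^2+|qy+p\nabla\log\eta|_T^2 .
\]
Since $qQ/H\ge\frac1{12}|qy|_T^2$, for large $p$ the negative gradient term is absorbed by the square and the first term of \eqref{eq:JPhi}. Multiply by $\Phi\eta_+^pf(\nu,\ip{X,\nu})$, where $f\ge0$ is smooth, and integrate. As $|\nabla f|_T^2\lesssim V$, Step 1 shows that the left side contributes $o(m_i)$. Hence
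\[
\int f(\nu,\ip{X,\nu})\,\eta_+^{p-1}\tr_ED^2\eta\;d\omega\le0,
\]
where $\nu=\nu(X)$ is the outer normal of $\Omega$.

Disintegrate $\omega$ with respect to $(\nu,\ip{X,\nu})$. Almost every fiber measure satisfies the same inequality without $f$. So its support is a nonempty $(7,0)$-set in $\Reg$, contained in a hyperplane $\{\ip{X,\nu_0}=s_0\}$, along which $\nu=\nu_0$. The invariant direction is orthogonal to $\nu_0$. By Lemma \ref{L:sets}(ii) and Lemma \ref{L:sandwich}(i), $\Omega$ is trivial, a contradiction.
\end{proof}

\section{Proof of the Bernstein theorem}\label{S8}

\begin{proposition}\label{P:split}
Every split limit is trivial.
\end{proposition}
\begin{proof}
Suppose not. After a blow-down, the whole axis $\R e$ is singular. Let $\varrho$ be the distance to the axis, and put
\[
z=\nabla\log\varrho,\qquad \sigma=\ip{D\varrho,\nu},\qquad\text{so that}\quad|z|^2+\sigma^2\varrho^{-2}=\varrho^{-2}.
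\]
Fix $p<1$ close to $1$, and put $\beta=p-2$ and $\varphi=H^p\varrho^\beta$. By Proposition \ref{P:tail}, $H^{2p}$ is uniformly integrable with respect to $\mu_j$ on compact sets, as $j\to\infty$. For $X$ on the axis,
\begin{equation}\label{eq:up}
\limsup_j\int_{B_s(X)}H^{2p+1}\lesssim s^{7-2p}.
\end{equation}
By Proposition \ref{P:sing} and \eqref{eq:stab}, $\mu_j(B_s(X))\gtrsim s^7$ for large $j$. By Lemma \ref{L:growth}, the part of this mass in $\{\varrho\le\delta s\}$ is $O(\delta^6s^7)$. Thus for a small absolute $\delta$, H\"older's inequality gives
\begin{equation}\label{eq:low}
\liminf_j\int_{B_s(X)\cap\{\varrho\ge\delta s\}}H^{2p+1}\gtrsim s^{7-2p}.
\end{equation}

\emph{Step 1: four integral relations.} Let $\psi$ be a cutoff equal to $1$ on $\{2\theta\le\varrho\le1,\ |\ip{X,e}|\le1\}$ and supported in $\{\theta\le\varrho\le2,\ |\ip{X,e}|\le2\}$. Write $[f]=\int f\varphi^2\psi^2$, and omit for the moment the terms containing $\nabla\psi$. The stability inequality and the equation for $H$ give
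\begin{align}
[V]&\le\big[\,|py+\beta z|_T^2\,\big],\label{eq:m1}\\
[V]&=\big[\,Q/H+(2p-1)|y|_T^2+2\beta T(y,z)\,\big].\label{eq:m2}
\end{align}
Integrating the divergences of $\varphi^2\psi^2Tz$ and $\varphi^2\psi^2Nz/H$, we get
\begin{align}
o(1)&\ge\big[\,6H\varrho^{-2}+2pT(y,z)+(2\beta-2)|z|_T^2\,\big],\label{eq:m3}\\
o(1)&=\Big[-\frac{\sigma V}{H\varrho}+\sum_ix_iT_i\big((2p-1)y_iz_i+(2\beta-2)z_i^2\big)\Big].\label{eq:m4}
\end{align}
To justify the $o(1)$ terms, let $w=\ip{\nu,e}$. With $X'=\varrho D\varrho$, we have
\[
\Div(TX'^\top)=6H+Hw^2+A(e^\top,e^\top),\qquad \Div(NX'^\top)=-\varrho\sigma V-N(e^\top,e^\top).
\]
Both $-A(e^\top,e^\top)$ and $|N(e^\top,e^\top)|/H$ are at most $C|\nabla w|_T^{2/3}\lesssim H$. By Lemma \ref{L:tangent}, $w\to0$ on $\Reg$. So $\int|\nabla w|_T^2\to0$ on compact subsets of $\Reg$, because $(L+V)w=0$. Since $\Sing$ carries no $\mu$-mass, uniform integrability shows that these errors tend to zero as $j\to\infty$.

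\emph{Step 2: a positive quadratic form.} We first take $p=1$ and $\beta=-1$. Add $\frac76$ times \eqref{eq:m1}, the identity \eqref{eq:m2}, the inequality \eqref{eq:m3} and $\frac32$ times \eqref{eq:m4}, arranged as $[\,\cdots]\le o(1)$ with $\frac16V$ remaining on the left. Since $V\le\frac74H^3$,
\[
\frac V6-\frac{3\sigma V}{2H\varrho}+\frac{6\sigma^2H}{\varrho^2}\ge\frac3{32}\frac{\sigma^2H}{\varrho^2}.
\]
By Lemma \ref{L:kato}, the other terms are at least
\[
\sum_iT_i\Big\{\Big(\varkappa(x_i)-\frac16\Big)y_i^2+2\Big(\frac76+\frac34x_i\Big)y_iz_i+\Big(\frac56+\frac{6x_i^2}{t_i}\Big)z_i^2\Big\}.
\]
We check that, for $-\frac34\le x<1$,
\[
\Big(\varkappa(x)-\frac16\Big)\Big(\frac56+\frac{6x^2}{1-x}\Big)-\Big(\frac76+\frac34x\Big)^2>0 .
\]
\begin{itemize}
\item For $x\ge\frac9{16}$, the product exceeds $\frac76\cdot5$, and the square is less than $4$.
\item For $0\le x\le\frac9{16}$, the expression is at least $\frac16-\frac74x+10x^2>0$.
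\item For $-\frac35\le x\le0$, it is at least $\frac16+\frac x3+(\frac{101}{16}+\frac{75}8x)x^2>0$.
\item For $x\le-\frac35$, it is at least $\frac13\cdot\frac{131}{60}-(\frac{43}{60})^2>0$.
\end{itemize}
Hence the integrand is at least $c(|y|_T^2+H\varrho^{-2})$. This persists for $p$ close to $1$, as the coefficients depend continuously on $p$.

\emph{Step 3.} Restoring the terms with $\nabla\psi$, and absorbing those that contain $y$, we obtain
\[
\int H^{2p+1}\varrho^{2p-6}\psi^2\lesssim\int H^{2p+1}\varrho^{2p-4}\Big(|\nabla\psi|^2+\frac{|\nabla\psi|}\varrho\Big)+o(1).
\]
By \eqref{eq:up}, the right side is bounded independently of $\theta$ as $j\to\infty$. By \eqref{eq:low}, each shell $\{\delta s\le\varrho\le s\}$ contributes a definite amount to the left side. So the left side is at least $c\log(1/\theta)$. This is a contradiction for small $\theta$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{THM}.} By Section \ref{S2}, it suffices to consider an admissible epigraph $\Omega$. If $r\equiv\infty$, then $\Omega$ is a cylinder by Proposition \ref{P:trivial}, and we are done. Suppose that $r<\infty$. Let
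\[
\mathcal R=\{e\in\mathbb S^8:\ip{\nu,e}\le0\text{ on }M\}.
\]
This set is closed, contains $e_*$, and does not contain $-e_*$. We reach a contradiction by showing that it is open. Fix $e\in\mathcal R$.

\emph{Step 1.} Let $\Omega^\infty=\lim R_i^{-1}\Omega$ be a blow-down. As $t\to\infty$, the sets $\Omega^\infty-te$ increase to a split limit, which is a cylinder by Proposition \ref{P:split}. If this cylinder is not $\R^9$, then $\Omega^\infty$ lies in a half-space parallel to $e$. A further blow-down is then nontrivial and satisfies Lemma \ref{L:sandwich}(ii), which is impossible. So the cylinder is $\R^9$. Hence there is $t_0>0$ such that $B_2+t_0e\subset R_i^{-1}\Omega$ along a subsequence.

\emph{Step 2.} We apply Korevaar's argument \cite{Ko} to $R_i^{-1}M$. Let $e'$ be the direction of $e+\varepsilon e_*$, with $\varepsilon>0$ small. Then $w=-\ip{\nu,e'}>0$. Write $X=x+te'$ with $x\perp e'$. On $|x|\le1$, the hypersurface lies in $\{t\le t_0\}$. There put
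\[
\phi=\tfrac12-|x|^2+\delta(t-t_0),\qquad \delta=\frac1{8(t_0+1)},\qquad \eta=e^{\Lambda\phi}-1 .
\]
The set $\{\phi\ge0\}$ is compact, and $\phi\ge\frac18$ on $B_{1/2}$.

Suppose that $w\le\delta/8$ at a positive maximum of $\eta/w$. Then $\ip{\nabla\phi,e'^\top}\ge\delta/2$, so $\ip{e',e_l}\phi_l\ge\delta/16$ for some $l$. The first-order condition says that $Ae'^\top$ is a negative multiple of $\nabla\phi$. Hence $\kappa_l<0$, so $T_l\ge H>0$ and $|\nabla\phi|_T^2\ge(\delta/16)^2H$. The second-order condition gives $L\eta\le-V\eta\le0$, and so $\Lambda|\nabla\phi|_T^2\le-L\phi\le14H$. This is impossible for large $\Lambda$.

Therefore $w\ge c(t_0)>0$ on $B_{1/2}$. Letting $\varepsilon\to0$ and $i\to\infty$, we find $\ip{\nu,e}\le-c(t_0)$ on all of $M$. Thus $e$ is an interior point of $\mathcal R$, and the proof is complete. \hfill\qed

\end{document}
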